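# The vanishing line and the edge of the local cohomology spectral sequence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dwyer, Greenlees and Iyengar construct a local cohomology spectral sequence for Gorenstein spaces with Noetherian mod p cohomology. We prove that its E₂-page always has a sharp vanishing line, and we compute every group on that line. This extends Symonds' regularity theorem from groups to all such spaces, including p-compact groups and compact p-adic analytic groups. The computation on the line is new even for finite groups. It disproves the strong form of Benson's regularity conjecture at every prime, and gives a counterexample of the smallest possible order, 256.

## 1. Introduction

Throughout, k = 𝔽_p, cohomology has coefficients in k, and gradings are cohomological. The graded dual of M is M^∨, with (M^∨)^j = Hom(M^{−j},k). We write 𝔪 for the ideal of elements of positive degree, and H^{s,j}_𝔪(M) for the degree j part of the s-th local cohomology module. The regularity of M is

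$$\operatorname{reg}M=\max\{s+j : H^{s,j}_{\mathfrak m}(M)\neq0\}.$$

Let X be a connected space such that H = H^*(X) is Noetherian, of Krull dimension n, and let R = C^*(X;k). We also allow profinite spaces, with continuous cochains. The ring spectrum R is *Gorenstein of shift a* if Hom_R(k,R) ≃ Σ^a k.

### Previously known results

Suppose that R is Gorenstein of shift a and that k has a unique right End_R(k)-module structure. The local cohomology theorem of Dwyer, Greenlees and Iyengar [DGI, 9.4] then gives a spectral sequence

$$H^{s,j}_{\mathfrak m}(H)\Longrightarrow H_{-s-j-a}(X).\tag{1}$$

This covers finite groups [Gr], compact Lie groups with orientable adjoint representation [BG], and p-compact groups [DGI, 10.2]. Cantarero, Castellana and Morales later added saturated fusion systems over finite p-groups [CCM]. Barthel, Castellana, Heard and Valenzuela obtained versions localized at other prime ideals [BCHV].

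The target of (1) vanishes for s+j > −a. These theorems do not say that the E₂-page vanishes there.

For finite groups, where a = 0, that vanishing is Benson's regularity conjecture [Be1]. Benson also proposed analogues for compact Lie groups, virtual Poincaré duality groups and p-adic Lie groups [Be2]. Symonds [Sy] proved the conjecture and some of its analogues. He showed that reg H^*_G(M) ≤ dim M − dim G when a compact Lie group G acts on a smooth manifold M with finite-dimensional mod p homology. Kessar and Linckelmann [KL] deduced the case of fusion systems.

Less is known on the line s+j = −a. For a finite group, H^{n,−n}_𝔪(H) ≠ 0 [Be1, Theorem 4.2]. The *strong form of Benson's conjecture* [GK] says that H^*(G) has a very strongly quasi-regular system of parameters. By [Be1, Corollary 4.7(c)] and Symonds' theorem, this is equivalent to

$$H^{s,-s}_{\mathfrak m}(H^*(G))=0\quad\text{for all } s<n.\tag{2}$$

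Benson proved (2) when dimension and depth differ by at most two [Be1]. Green and King verified it for all groups of order less than 256 [GK].

### New results

Let 𝒜 be Rector's category of H. Its objects are the pairs (V,f), where V is an elementary abelian p-group, possibly trivial, and f: H → H^*V is a finite map of unstable algebras. Here *finite* means that H^*V is a finitely generated H-module. The morphisms are the injections compatible with the maps f.

Let 𝒜_{≥s} be the full subcategory of objects of rank at least s. Define

> c_s(X) = the number of connected components of 𝒜_{≥s−1} in which the largest rank of an object is exactly s.

Let ΓR be the stable Koszul complex of R at 𝔪, written Cell_k R in [DGI], and put

$$\Omega=(H^*\Gamma R)^\vee .$$

Our first theorem needs no Gorenstein hypothesis.

**Theorem A.** *For every connected X with Noetherian mod p cohomology and every s ≥ 0,*

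$$H^{s,j}_{\mathfrak m}(\Omega)=0\ \text{ if } s+j>0,\qquad \dim_k H^{s,-s}_{\mathfrak m}(\Omega)=c_s(X).$$

**Theorem B.** *Suppose also that R is Gorenstein of shift a. Then the spectral sequence (1) exists with no further hypothesis, and*

$$H^{s,j}_{\mathfrak m}(H)=0\ \text{ if } s+j>-a,\qquad \dim_k H^{s,-s-a}_{\mathfrak m}(H)=c_s(X).$$

*In particular reg H = −a.*

To my knowledge, the following two cases of the regularity statement were not known.

**Corollary C.**

1. *If G is a p-compact group of dimension d, then reg H^\*(BG) = −d.*
2. *If G is a compact p-adic analytic group of dimension d with mod p orientation character ε, then reg H^\*(G;ε) = d.*

**Corollary D.** *A finite group G satisfies the strong form of Benson's conjecture if and only if c_s(BG) = 0 for all s < n. For every prime p there is a group of order p⁸ and p-rank 6 with H^{5,−5}_𝔪(H^\*(G)) ≠ 0. Hence the conjecture is false, and the smallest order of a counterexample is 256.*

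The theorem of [DGI] also applies to ring spectra that are not mod p cochain algebras. Section 8 shows that the vanishing line can fail for those, and even for rational spaces.

### Method and credit

Symonds' proof uses Duflot's filtration [Du] of the equivariant cohomology of a manifold. Our spaces come with no manifold, so we construct such a filtration algebraically, on every page of the spectral sequence at once. Its layers are exact functors. Degree bounds and calculations therefore pass from the E₂-page to the abutment.

Several ingredients are adapted from earlier work.

- The base change in Section 4 is an algebraic form of Quillen's flag manifold trick, and follows Bourguiba, Zarati and Lannes [BoZ].
- The depth argument in Lemma 2 is that of Broto and Henn [BH].
- Proposition 4 is modelled on the description of the Atiyah–Bredon complex by Allday, Franz and Puppe [AFP]. See [BLSZ] for an unstable-module version of that complex.

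## 2. The spectral sequence

Let A be a commutative k-algebra spectrum, and write H^jA = π_{−j}A. Let z be a finite family of homogeneous classes, of even degree if p is odd. Let Γ_zA be the tensor product over A of the fibres of the maps A → A[1/z_i].

Filtering by the number of inverted classes gives a spectral sequence of H^*A-modules [DGI, proof of 9.3]:

$$E_2^i=H^i_{(z)}(H^*A)\Longrightarrow H^*\Gamma_zA,\qquad d_r:E_r^i\to E_r^{i+r}.\tag{3}$$

We grade each column E_r^i by total degree, so that d_r has degree +1. There are finitely many columns. The abutment has a finite decreasing filtration F^i, with F^i/F^{i+1} = E_∞^i.

The construction is natural for ring maps. If z′ generates an ideal with the same radical as (z), then the filtered maps

$$\Gamma_zA\leftarrow\Gamma_{z,z'}A\to\Gamma_{z'}A$$

are isomorphisms on E₂. They are therefore isomorphisms on all later pages and on the filtered abutments. These identifications are natural, and concatenating three families shows that they are transitive. So from E₂ onwards, (3) depends only on the radical of (z). We write ΓA when that radical is 𝔪.

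By local duality, each H^i_𝔪(H)^∨ is a finitely generated H-module. By (3), so is Ω.

**Lemma 1.** *If Hom_R(k,R) ≃ Σ^a k, then ΓR ≃ Σ^a Hom_k(R,k). In particular Ω is a free H-module on one generator of degree a.*

*Proof.* Put ω = Hom_k(ΓR,k), so that H^*ω = Ω. Since Ω is finite-dimensional in each degree, ΓR ≃ Hom_k(ω,k). Hence

$$\Sigma^ak\simeq\operatorname{Hom}_R(k,\Gamma R)\simeq\operatorname{Hom}_k(k\otimes_R\omega,k).$$

So k⊗_Rω has one-dimensional cohomology, in degree a.

Let N be an R-module whose lowest nonzero cohomology lies in degree b. Then Tor_q^H(k,H^*N) lies in internal degrees at least b+q. Thus the Künneth spectral sequence for k⊗_R N vanishes in total degrees below b. It follows that H^bN → H^b(k⊗_R N) is injective.

Apply this to ω. We find that Ω begins in degree a, and that a nonzero class there defines a map Σ^{−a}R → ω which becomes an equivalence after applying k⊗_R−. The cohomology of its cofibre is bounded below, so the same observation shows that the cofibre is zero. Now dualize. ∎

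Lemma 1 turns (3) into (1). It also shows that Theorem B follows from Theorem A. For the equality reg H = −a, note that n is the largest rank in 𝒜, so c_n(X) ≥ 1.

## 3. Smith diagrams

This section is pure algebra. Fix an elementary abelian p-group E of rank n, written additively. Let S be the symmetric algebra on the dual of E. Linear forms have degree ν, where ν = 1 if p = 2 and ν = 2 otherwise. For v ∈ E, let e_v be the product of all linear forms x with x(v) ≠ 0.

A *translation along v* on a graded S-module N is a sequence of k-linear operators ∂₀ = id, ∂₁, ∂₂, …, with ∂_i of degree −iν, such that

$$\partial_i x-x\,\partial_i=x(v)\,\partial_{i-1}\tag{4}$$

for all linear forms x and all i ≥ 1. Equivalently, ψ = Σ ∂_i t^i satisfies ψ(xm) = (x + x(v)t)ψ(m). If (∂_i) is a translation on N, then ((−1)^i ∂_i^∨) is a translation on N^∨.

A *diagram* M is a contravariant functor V ↦ M_V from the poset of subgroups of E to graded S-modules. Its value at the trivial subgroup is M₀.

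**Definition.** M is a *Smith diagram* if the following hold.

- **(S1)** Every M_V is finitely generated.
- **(S2)** For all V and v, the map M_{V+⟨v⟩} → M_V becomes an isomorphism after inverting e_v.
- **(S3)** For each v, the modules M_V with v ∈ V admit translations along v which commute with the maps between them.

Morphisms of diagrams are not required to respect translations. Conditions (S1) and (S2) pass to kernels, cokernels and extensions.

For any diagram M, form the chain complex

$$Z_q(M)=\bigoplus_{V_0<\dots<V_q}M_{V_q}.$$

Its boundary is the alternating sum of deletions, where deleting V_q uses the map M_{V_q} → M_{V_{q−1}}. The poset has a least element, so the augmentation Z(M) → M₀ is a quasi-isomorphism.

Let Z^{≥s} be the subcomplex on the chains with rank V₀ ≥ s, and put

$$L^sM=Z^{\ge s}/Z^{\ge s+1}=\bigoplus_{\operatorname{rank}V=s}L_VM .$$

Here L_V M is the summand on the chains with V₀ = V.

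**Lemma 2.** *Let M be a Smith diagram. Then H_q(L^sM) = 0 for q > 0, and H₀(L^sM) is either zero or Cohen–Macaulay of dimension s.*

*Proof.* Fix V of rank s and q ≥ 0, and put N = H_q(L_V M). This module is finitely generated.

*Step 1: N has dimension at most s.* Let 𝔭 be a prime of S which does not contain all the linear forms vanishing on V. Then there is a v ∉ V on which all linear forms in 𝔭 vanish. In particular e_v ∉ 𝔭.

Localize at 𝔭 and put r(U) = U + ⟨v⟩. By (S2), all the maps M_{r(U)} → M_U are now isomorphisms. The map r retracts both posets {U ≥ V} and {U > V} onto {U ≥ r(V)}, and U ≤ r(U). The usual prism homotopy therefore shows that the chain complex of {U ≥ r(V)}, with coefficients in M_𝔭, includes quasi-isomorphically into the chain complexes of both posets.

The quotient of these last two complexes is (L_V M)_𝔭, which is thus acyclic. So N is supported on the s-dimensional linear subspace defined by V.

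*Step 2: if N ≠ 0, then N has depth at least s.* By (S3), N has a translation along every v ∈ V. Choose a basis v₁,…,v_s of V and linear forms x_i with x_i(v_j) = δ_{ij}.

The translation along v_j commutes with x₁,…,x_{j−1}, so it descends to N/(x₁,…,x_{j−1})N. Suppose that m ≠ 0 in this quotient and x_j m = 0. The quotient is bounded below, so there is a largest i with ∂_i m ≠ 0. Then (4) gives

$$0=\partial_{i+1}(x_jm)=\partial_im,$$

a contradiction. So x₁,…,x_s is a regular sequence on N. Hence every H_q(L^sM) is zero or Cohen–Macaulay of dimension s.

*Step 3.* We show, by downward induction on s, that every nonzero submodule of H_*(Z^{≥s}) has dimension at least s. This is vacuous for s = n+1.

Assume it for s+1. The connecting maps H_q(L^sM) → H_{q−1}(Z^{≥s+1}) then vanish, by Step 1. This gives exact sequences

$$0\to H_q(Z^{\ge s+1})\to H_q(Z^{\ge s})\to H_q(L^sM)\to0 .$$

A nonzero submodule of a Cohen–Macaulay module of dimension s has dimension s, which completes the induction.

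Finally, H_q(Z^{≥0}) = 0 for q > 0. The exact sequences then give H_q(L^sM) = 0 for all s and all q > 0. ∎

Let Č be the extended Čech complex on a basis of linear forms. It is an exact functor, and it computes local cohomology at 𝔪. For a bounded cochain complex Q of diagrams, define

$$h^{s,m}(Q)=H^m(\check C L^sQ).$$

Here we take the total complex, counting chain degree q as cochain degree −q. The internal grading is carried along separately. The sequence

$$0\to L^{s+1}\to Z^{\ge s}/Z^{\ge s+2}\to L^s\to0\tag{5}$$

gives natural connecting maps d: h^{s,m} → h^{s+1,m+1}. For a Smith diagram M, put C^s(M) = h^{s,s}(M), with differential d.

**Proposition 3.** *If M is a Smith diagram, then h^{s,m}(M) = 0 for m ≠ s, and*

$$H^s(C^\bullet(M))\cong H^s_{\mathfrak m}(M_0).$$

*The functor C^• preserves short exact sequences of Smith diagrams.*

*Proof.* By Lemma 2, h^{s,m}(M) = H^m_𝔪(H₀L^sM), and this vanishes for m ≠ s. The long exact sequence for h then gives exactness of C^•.

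The filtration of ČZ(M) by the subcomplexes ČZ^{≥s} gives a spectral sequence with first page (h,d), converging to H^*_𝔪(M₀). It is concentrated on the line m = s, so it has no further differentials. ∎

**Proposition 4.** *Let V ↦ K_V be a covariant functor to finitely generated graded S-modules. Suppose that each diagram H^i_𝔪(K)^∨ is a Smith diagram. Then there are isomorphisms, preserving internal degree,*

$$C^s\big(H^i_{\mathfrak m}(K)^\vee\big)\cong H_{i-s}(L^sK^\vee).$$

*Up to sign, they identify d with the connecting map of (5) for the diagram K^∨.*

*Proof.* Put Q = (ČK)^∨, so that H^{−i}Q = H^i_𝔪(K)^∨. We compute h(Q) in two ways.

By Proposition 3, a Smith diagram placed in cochain degree l has h^{s,m} = 0 unless m = s+l. So h^{s,m}(τ_{>l}Q) vanishes for m ≤ s+l, and h^{s,m}(τ_{<l}Q) vanishes for m ≥ s+l. The truncation maps

$$Q\leftarrow\tau_{\le l}Q\to(H^lQ)[-l]$$

therefore induce isomorphisms h^{s,s+l}(Q) ≅ C^s(H^lQ). These are compatible with d.

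Next, dualizing the projection ČK → K gives an injection K^∨ → Q. Each term of its cokernel is a sum of modules on which one of the basic linear forms acts invertibly. The Čech complex of such a module is acyclic, so Č(K^∨) → ČQ is a quasi-isomorphism. Since K^∨ is 𝔪-torsion, Č(K^∨) → K^∨ is also a quasi-isomorphism.

Both are maps of complexes of diagrams, and Č commutes with Z^{≥s}. Hence h^{s,m}(Q) ≅ H_{−m}(L^sK^∨), compatibly with connecting maps. Take l = −i and m = s−i. ∎

## 4. Input from unstable algebra

Let T_V denote Lannes' functor. We use the following published results.

**(L1)** [La] The functor T_V is exact. It commutes with suspensions, tensor products and colimits, and it takes unstable algebras to unstable algebras.

For a connected Noetherian unstable algebra A, the algebra T_VA is a finite product of connected algebras T_V(A;f). These are indexed by the unstable algebra maps f: A → H^*V. For an unstable A-module N, the module T_VN splits accordingly into factors T_V(N;f).

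There is a natural coaction T_VA → H^*V ⊗ T_VA. If A = H^*W with W elementary abelian, the factors are indexed by the homomorphisms φ: V → W. Each factor is H^*W, with coaction induced by (v,w) ↦ φ(v)+w.

**(L2)** [Re, BrZ] The category 𝒜 has finitely many isomorphism classes, and its largest rank is n. The map ρ: H → lim_𝒜 H^*V has nilpotent kernel. Every element of its target has a p^l-th power in the image, for some l.

**(L3)** [He, §1] Let A be a connected Noetherian unstable algebra and N a finitely generated unstable A-module. If f is finite, then T_V(N;f) is finitely generated over A.

Moreover, N embeds in an unstable A-module which has a finite filtration whose quotients are suspensions of modules H^*W. Here A acts on each H^*W through a finite map.

**(L4)** [DW2] If A is a finitely generated polynomial unstable algebra, then each T_V(A;f) is polynomial.

**(L5)** [La, Mo] The pro-p completion of X is a cofiltered system {X_α} of p-finite spaces with colim C^*(X_α) ≃ R. There is a natural isomorphism

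$$T_VH\cong\operatorname{colim}_\alpha H^*\operatorname{Map}(BV,X_\alpha).$$

Under it, the coaction is induced by the translation action of BV on the mapping spaces.

### An algebraic flag bundle

Put B = H^*E, and regard S as its polynomial part. Let D = S^{GL(E)} be the Dickson algebra, which is polynomial on n generators.

**Lemma 5.** *For some power q of p, the polynomial algebra P = {d^q : d ∈ D} has a finite map of unstable algebras δ: P → H with the following property. For V ≤ E, an unstable algebra map f: H → H^\*V is finite if and only if fδ is the restriction map ι_V: P → H^\*V.*

*Proof.* Every V occurring in 𝒜 embeds in E, uniquely up to GL(E). So restriction defines a map D → lim_𝒜 H^*V.

By (L2), there is a power q₁ of p such that the q₁-th powers of all elements of D map into the image of ρ. There is also a power q₂ ≥ p of p with (ker ρ)^{q₂} = 0. Put q = q₁q₂.

For homogeneous d ∈ D, choose h such that ρ(h) is the image of d^{q₁}, and set δ(d^q) = h^{q₂}. This is independent of h, and it defines a ring homomorphism. It commutes with the total Steenrod power, because that operation is multiplicative and commutes with ρ. It commutes with the Bockstein, which vanishes on p-th powers.

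If f is finite, then fδ = ι_V by construction. The converse holds because ι_V is finite.

Finally, H/ker ρ embeds in a finite product of rings H^*V, so it is finite over P. Since ker ρ is nilpotent and H is Noetherian, H is finite over P. ∎

For V ≤ E, define

$$P_V=T_V(P;\iota_V),\qquad H_V=T_V(H;\iota_V),$$

regarding H as a P-module. By Lemma 5, H_V is the product of the T_V(H;f) over all finite f. By (L3), both P_V and H_V are finite over P.

Let res_V: B → H^*V be restriction. The inclusion P ⊂ B induces maps

$$P_V\to T_V(B;\operatorname{res}_V)=B,$$

compatibly in V. **These maps make B a free P_V-module.** Indeed, P_V is polynomial by (L4), and it has dimension at most n. The finitely generated P_V-module B has depth n, so it is free by the Auslander–Buchsbaum formula.

Now set

$$K_V=H_V\otimes_{P_V}B\ \cong\ T_V(H\otimes_PB;\operatorname{res}_V).$$

The isomorphism comes from (L1). This is a covariant functor to finitely generated S-modules, concentrated in nonnegative degrees. Its degree zero part is the space of functions on the set of finite maps H → H^*V.

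The next lemma is an instance of algebraic Smith theory [DW1].

**Lemma 6.** *The map K_V → K_{V+⟨v⟩} becomes an isomorphism after inverting e_v.*

*Proof.* For any finitely generated unstable B-module N, put N_V = T_V(N;res_V). We prove the assertion for all such N. By exactness, the class of N for which it holds is closed under suspensions, extensions and kernels.

Apply (L3) to N and then to the cokernel of the resulting embedding. This expresses N as the kernel of a map between two modules filtered by suspensions of modules H^*W with W ≤ E. So we may assume N = H^*W.

Then N_V = H^*W if V ≤ W, and N_V = 0 otherwise. The map is thus an isomorphism unless V ≤ W and v ∉ W. In that case some linear form vanishes on W but not on v, so e_v annihilates both sides. ∎

## 5. The spectral sequence consists of Smith diagrams

Let R_V be the factor of the commutative ring spectrum

$$\operatorname{colim}_\alpha C^*\operatorname{Map}(BV,X_\alpha)$$

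obtained by inverting the idempotent that corresponds to the finite maps f. By (L5), H^*R_V = H_V and R₀ ≃ R.

The restriction of a finite map to a subgroup is finite, so R_V is a covariant functor of V. Form the spectral sequence (3) for each R_V, using the generators of P as the family z.

Let Y be any one of the following covariant functors of V:

- a column E_r^i, with 2 ≤ r ≤ ∞;
- the cycles or the boundaries in such a column;
- a subquotient F^i/F^j of the abutment.

Each Y_V is naturally an H_V-module. Define a diagram Y^♯ by

$$Y^\sharp_V=(Y_V\otimes_{P_V}B)^\vee,$$

with S acting through B. Since B is free over each P_V, the operation ♯ is exact.

Write ℰ_r^i = (E_r^i)^♯. Flat base change gives H^i_𝔪(H_V) ⊗_{P_V} B = H^i_𝔪(K_V). Because the columns are graded by total degree, we obtain

$$(\mathcal E_2^i)^j=\big(H^i_{\mathfrak m}(K)^\vee\big)^{i+j}.\tag{6}$$

**Proposition 7.** *Each Y^♯ is a Smith diagram.*

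*Proof.* **Conditions (S1) and (S2).** For ℰ₂^i, condition (S1) follows from (6) and local duality.

By Lemma 6 and finite generation, the kernel and cokernel of K_V → K_{V+⟨v⟩} are annihilated by a power of e_v. By the long exact sequences of local cohomology, the same is true for the induced map on H^i_𝔪, and hence for its dual. This gives (S2) for ℰ₂^i.

All the other diagrams Y^♯ are obtained from the ℰ₂^i by finitely many shifts, kernels, cokernels and extensions. So they satisfy (S1) and (S2) too.

**Condition (S3).** Fix v ∈ E, and consider only subgroups V containing v. The homomorphism ℤ/p → V with 1 ↦ v makes Bℤ/p act on Map(BV,X_α), naturally in V.

For each finite skeleton Δ of the standard model of Bℤ/p, the action gives a map of commutative ring spectra

$$\mu:R_V\to C^*(\Delta)\otimes_kR_V .$$

The idempotent defining R_V is preserved because Δ is connected. Restricting μ to the base point gives the identity. So μ(z_i) − 1⊗z_i is nilpotent, and the families μ(z) and 1⊗z generate ideals with the same radical.

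By Section 2, μ induces a map of spectral sequences from E₂ onwards, and a map of filtered abutments. We may compute the target using 1⊗z. It is then H^*Δ tensored with the spectral sequence of R_V. We therefore obtain maps

$$Y_V\to H^*\Delta\otimes Y_V .$$

These maps are semilinear over the coaction on H_V. They are natural in V and in Δ, and they restrict to the identity at the base point.

Project H^*(Bℤ/p) onto its polynomial part k[t], killing the exterior generator if p is odd. Letting Δ grow, we get compatible maps Y_V → Y_V[t]/(t^l) for all l.

The coactions of (L1) similarly give ring maps P_V → P_V[t] and B → B[t]. By naturality, these are compatible with P_V → H_V and P_V → B. On linear forms, the map for B is x ↦ x + x(v)t.

We can therefore tensor the maps for Y_V and B over the map for P_V. Passing to the limit over l gives

$$\psi:Y_V\otimes_{P_V}B\to(Y_V\otimes_{P_V}B)[[t]].$$

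This map preserves degree, is the identity modulo t, and satisfies ψ(xm) = (x + x(v)t)ψ(m). Its coefficients form a translation along v, natural in V. Dualizing gives (S3). ∎

## 6. Proof of Theorem A

Let M = (F⁰)^♯ be the Smith diagram obtained from the whole abutment. It has a finite increasing filtration by the Smith diagrams

$$G_i=(F^0/F^{i+1})^\sharp,\qquad G_{-1}=0,\qquad G_i/G_{i-1}=\mathcal E_\infty^i .$$

By Propositions 3 and 7, C^s(ℰ_{r+1}^i) is the homology of

$$C^s(\mathcal E_r^{i+r})\to C^s(\mathcal E_r^i)\to C^s(\mathcal E_r^{i-r}),\tag{7}$$

where both maps have degree +1. Likewise C^•(M) is filtered, with quotients C^•(ℰ_∞^i).

### The vanishing line

Proposition 4 and (6) give

$$C^s(\mathcal E_2^i)^j\cong H_{i-s}(L^sK^\vee)^{\,i+j}.\tag{8}$$

The complex L^sK^∨ lies in nonnegative chain degrees and nonpositive internal degrees. Using (7), we conclude that for 2 ≤ r ≤ ∞,

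$$C^s(\mathcal E_r^i)^j=0\quad\text{unless}\quad s\le i\le -j.\tag{9}$$

Hence C^s(M)^j = 0 for s+j > 0. By Proposition 3, H^{s,j}_𝔪(M₀) = 0 for s+j > 0.

Choose a homogeneous P-basis of B. It consists of 1 and elements of positive degree. Since M₀ = (H^*ΓR ⊗_P B)^∨, and local cohomology can be computed over P, we have

$$H^{s,j}_{\mathfrak m}(M_0)\cong\bigoplus_{b}H^{s,\,j+|b|}_{\mathfrak m}(\Omega),$$

where b runs over the basis. The summand b = 1 proves the vanishing assertion of Theorem A. That assertion in turn kills all the other summands when j = −s. So

$$H^{s,-s}_{\mathfrak m}(\Omega)\cong H^{s,-s}_{\mathfrak m}(M_0).$$

### The groups on the line

For a Smith diagram N, put

$$\gamma(N)=\operatorname{coker}\big(d:C^{s-1}(N)^{-s}\to C^s(N)^{-s}\big).$$

Since C^{s+1}(M)^{−s} = 0, Proposition 3 gives H^{s,−s}_𝔪(M₀) = γ(M). We claim that

$$\gamma(M)\cong\gamma(G_s)\cong\gamma(\mathcal E_\infty^s)\cong\gamma(\mathcal E_2^s).$$

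Each step follows from (9).

1. For i > s, the complex C^•(ℰ_∞^i) vanishes in internal degree −s. This gives the first isomorphism.
2. The map C^•(G_s) → C^•(ℰ_∞^s) is surjective. It is bijective on C^s, because C^s(G_{s−1}) = 0. This gives the second.
3. For σ ∈ {s−1,s} and r ≥ 2, both C^σ(ℰ_r^{s+r})^{−s−1} and C^σ(ℰ_r^{s−r}) vanish. So no differential in (7) enters or leaves C^σ(ℰ_r^s)^{−s}. This gives the third.

Let 𝒳 be the finite poset of pairs (V,f), with V ≤ E and f: H → H^*V finite, ordered by restriction. Let 𝒳_{≥s} be the subposet of pairs of rank at least s.

In internal degree zero, K_V^∨ has the finite maps f as a basis. So the degree zero part of Z(K^∨) is the simplicial chain complex of 𝒳, filtered by the subposets 𝒳_{≥s}. By (8) and Proposition 4,

$$\gamma(\mathcal E_2^s)\cong\operatorname{coker}\Big(H_1(\mathcal X_{\ge s-1},\mathcal X_{\ge s})\to H_0(\mathcal X_{\ge s},\mathcal X_{\ge s+1})\Big).$$

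By the exact sequence of the triple, this is the image of

$$H_0(\mathcal X_{\ge s},\mathcal X_{\ge s+1})\to H_0(\mathcal X_{\ge s-1},\mathcal X_{\ge s+1}).$$

That image has as a basis the components of 𝒳_{≥s−1} whose largest rank is exactly s.

### Comparison of 𝒳 with 𝒜

Let (V,f) ∈ 𝒳. Any morphism of 𝒜 into or out of (V,f) lifts to an inequality in 𝒳, after replacing its other end by an isomorphic object. For a morphism into (V,f), take its image. For a morphism V → W out of it, extend the inclusion V ≤ E to an embedding of W. This is possible because rank W ≤ n.

So each component of 𝒳_{≥s−1} meets every isomorphism class in the corresponding component of 𝒜_{≥s−1}. In particular the two have the same largest rank. Every component of 𝒜_{≥s−1} arises in this way.

It remains to show that two elements ξ, ξ′ of 𝒳 of rank s which are isomorphic in 𝒜 lie in the same component of 𝒳_{≥s−1}. The group GL(E) acts on 𝒳, and ξ′ = gξ for some g. This group is generated by elements fixing a hyperplane pointwise. For such a generator g, restricting ξ to its intersection with that hyperplane gives a common lower bound of ξ and gξ, of rank at least s−1. So ξ and ξ′ are connected in 𝒳_{≥s−1}.

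Thus the components of largest rank s correspond bijectively, and dim H^{s,−s}_𝔪(Ω) = c_s(X). This proves Theorem A, and with Lemma 1 it proves Theorem B. ∎

## 7. Proofs of the corollaries

**Proof of Corollary C.** For a p-compact group G of dimension d, the ring H^*(BG) is Noetherian and C^*(BG) is Gorenstein of shift d [DGI, 10.2]. So part 1 follows from Theorem B.

For part 2, choose an open normal uniform subgroup U of G, and put π = G/U and A = C^*(U;k). By Lazard [Lz], H^*(U) is a finite-dimensional Poincaré duality algebra of formal dimension d. The orientation character is ε = Hom(H^d(U),k).

We have R = A^{hπ}. By Evens' finite generation theorem, H is finite over H^*(π). So H is Noetherian, and Γ can be computed using parameters from H^*(π).

The local cohomology theorem for the finite group π [Gr] says that the norm map identifies N_{hπ} with Γ(N^{hπ}) for finite kπ-modules N. The same then holds for bounded complexes of such modules. Hence ΓR ≃ A_{hπ} as R-modules.

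Poincaré duality gives a π-equivariant equivalence of A-modules Hom_k(A,k) ≃ Σ^d(A⊗ε). Therefore

$$\operatorname{Hom}_k(\Gamma R,k)\simeq\operatorname{Hom}_k(A,k)^{h\pi}\simeq\Sigma^dC^*(G;\varepsilon).$$

So Ω^j ≅ H^{j+d}(G;ε), as H-modules. Theorem A gives reg Ω = 0, and the result follows. ∎

**Proof of Corollary D.** For a finite group G, the ring spectrum C^*(BG) is Gorenstein of shift 0 [DGI, 10.3]. The equivalence with (2) is then immediate from Theorem B.

By [La], unstable algebra maps H^*(G) → H^*V correspond to conjugacy classes of homomorphisms V → G, and the finite maps correspond to injections. So 𝒜 is equivalent to Quillen's category of elementary abelian p-subgroups of G, with morphisms induced by conjugation and inclusion.

Let 2 ≤ l < m. Let 𝔽 be the field of order p^m, and let A ⊂ 𝔽 be an additive subgroup of order p^l. Define

$$G=\left\{\begin{pmatrix}1&x&z\\0&1&y\\0&0&1\end{pmatrix}: x\in A,\ \ y,z\in\mathbb F\right\}.$$

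This group has order p^{l+2m}. Two elements (x,y,z) and (x′,y′,z′) commute exactly when xy′ = x′y.

The subgroups V = {y = 0} and W = {x = 0} are normal and elementary abelian. Their ranks are s = l+m and 2m. An element with x ≠ 0 has centralizer of order p^s, so the p-rank of G is n = 2m > s.

Let U ≤ V have rank at least s−1. Since s−1 > m, the subgroup U contains an element (x,0,z) with x ≠ 0. The centralizer of that element is V. So every elementary abelian subgroup containing U lies in V.

The subgroups of V of rank at least s−1 are therefore closed under conjugation and under passage to elementary abelian overgroups. They are also closed under passage to subgroups of rank at least s−1. They thus form a component of 𝒜_{≥s−1}, with largest rank s. Hence c_s(BG) ≥ 1, and

$$H^{s,-s}_{\mathfrak m}(H^*(G))\ne0\qquad\text{with } s<n .$$

Taking l = 2 and m = 3 gives |G| = p⁸, s = 5 and n = 6. For p = 2 the order is 256. By [GK], no group of smaller order is a counterexample. ∎

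## 8. The restriction to mod p cochains is necessary

Over any field κ, consider the commutative differential graded algebra

$$A=\kappa[x,y,u,w]/(u^2,w^2)\otimes\Lambda(e),\qquad de=x^2u-y^2w,$$

where x, y, u, w have degree 2 and e has degree 5. Its cohomology is connected and Noetherian.

The algebra A is finite and free over κ[x,y]. Taking the coefficient of uwe, which has degree 9, defines a perfect pairing of differential graded κ[x,y]-modules. Since κ[x,y] is Gorenstein of shift 2, A is Gorenstein of shift a = −7.

The odd part of H^*A is Ann(de)·e. This is the free κ[x,y]-module on uwe and (x²u + y²w)e. The second generator has degree 11, so H^{2,7}_𝔪(H^*A) ≠ 0. Therefore

$$\operatorname{reg}H^*A\ge9>7=-a.$$

Taking κ = 𝔽_p shows that the vanishing line fails for general Gorenstein commutative 𝔽_p-algebras. Taking κ = ℚ gives a model of a simply connected space, so it also fails for rational cochains.
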